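\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\setZ}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\p}{\mathsf{P}}
\newcommand{\Prec}{\mathsf{prec}}
\newcommand{\Cmax}{C_{\mathsf{max}}}
\newcommand{\algbox}[2]{\begin{center}\fbox{\begin{minipage}{14cm}\textsc{#1}\vspace{1mm}\hrule\vspace{1mm}#2\end{minipage}}\end{center}}

\title{Scheduling with Communication Delays:\\ Gaussian Rounding and Hardness of Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study makespan minimization for precedence-constrained jobs on $m$ identical machines, where passing a result from one machine to another takes $c$ units of time. The best known approximation ratio for this problem, $\p \mid \Prec, c \mid \Cmax$, is $O(\log c\cdot\log m)$, due to Davies, Kulkarni, Rothvoss, Tarnawski and Zhang. Whether a constant ratio is possible is a question from the list of ten open problems of Schuurman and Woeginger.

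We give an $O(\sqrt{\log c}\cdot\log\min\{c,m\})$-approximation algorithm. In particular the ratio is $O(\log^{3/2}c)$ for any number of machines. The algorithm rounds a semidefinite program by taking, for each job, the maximum of a Gaussian process over its predecessors. We also show that no constant ratio is possible unless $\mathrm{P}=\mathrm{NP}$. For every large fixed $c$, the problem is NP-hard to approximate within $\Omega((\log\log c)^{1/3})$, even with unit-length jobs and unlimited machines.
\end{abstract}

\section{Introduction}

An instance of precedence-constrained scheduling consists of $m$ identical machines, a set $J$ of $n$ jobs with positive integer lengths $p_j$, and a partial order $\prec$ on $J$. Each job runs without interruption on one machine, and if $j\prec k$ then $k$ may not start before $j$ ends. The objective is the \emph{makespan}, the time at which all jobs are done. Graham~\cite{Gra66} showed that greedy list scheduling is within a factor $2$ of the optimum.

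This model treats the output of a job as instantly available everywhere, which is unrealistic when the machines are connected by a network. Rayward-Smith~\cite{RS87} and Papadimitriou and Yannakakis~\cite{PY90} therefore added a \emph{communication delay} $c\in\setZ_{\ge0}$. If $j\prec k$ and the two jobs run on different machines, then $k$ must wait a further $c$ time units after $j$ ends. The resulting problem is written\footnote{In this three-field notation, $\p$ means that $m$ is part of the input, $\p\infty$ that machines are unlimited, and $p_j=1$ that all jobs have unit length. Jobs may not be duplicated. In approximation ratios we assume $c,m\ge2$, since otherwise list scheduling has a constant ratio.} $\p \mid \Prec, c \mid \Cmax$, and its variant with unlimited machines is $\p\infty \mid \Prec, c \mid \Cmax$.

For three decades the known approximation ratios grew linearly in $c$. Then Davies, Kulkarni, Rothvoss, Tarnawski and Zhang~\cite{DKR20} obtained $O(\log c\cdot\log m)$, which becomes $O(\log c\cdot\log n)$ for unlimited machines. To our knowledge these bounds have not been improved, and the known hardness factors are small constants. Schuurman and Woeginger~\cite[Open Problem 3]{SW99} asked whether $\p\infty \mid \Prec, c \mid \Cmax$ has a constant-factor approximation. The question was raised again by Bansal~\cite{Ban17} and was left open in~\cite{DKR20}.

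\subsection{Our Contributions}

Our first result improves the main theorem of~\cite{DKR20} by a factor of at least $\Omega(\sqrt{\log c})$ for all values of $c$ and $m$.

\begin{theorem}\label{thm:main}
The problem $\p \mid \Prec, c \mid \Cmax$, with arbitrary job lengths, has a randomized $O(\sqrt{\log c}\cdot\log\min\{c,m\})$-approximation algorithm that runs in expected polynomial time. In this ratio, $c$ may be replaced by $\min\{c,n\}$.
\end{theorem}

No schedule uses more than $n$ machines, so the theorem also covers $\p\infty$. There it removes the dependence on the number of jobs.

\begin{corollary}
Both $\p \mid \Prec, c \mid \Cmax$ and $\p\infty \mid \Prec, c \mid \Cmax$ have randomized approximation algorithms with ratio $O(\log^{3/2}\min\{c,n\})$.
\end{corollary}

One would like to remove the dependence on $c$ as well. Our second result shows that this is impossible, which answers the question of Schuurman and Woeginger in the negative.

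\begin{theorem}\label{thm:hard}
There is a constant $\gamma>0$ such that the following holds for $\p\infty \mid \Prec, p_j=1, c \mid \Cmax$.
\begin{enumerate}
\item[(a)] For every sufficiently large fixed $c$, it is NP-hard to approximate the problem within a factor $\gamma(\log\log c)^{1/3}$. In particular, if $c$ is part of the input, then no constant ratio is possible unless $\mathrm P=\mathrm{NP}$.
\item[(b)] If $c$ is part of the input, then no polynomial-time algorithm has ratio $\gamma(\log\log n)^{1/3}$ unless $\mathrm{NP}\subseteq\mathrm{DTIME}(N^{O(\log\log N)})$.
\end{enumerate}
\end{theorem}

The same bounds hold for $\p \mid \Prec, c \mid \Cmax$, by taking $m=n$. So for fixed $c$, the best achievable ratio is bounded by a function of $c$ alone, and it tends to infinity with $c$. We do not determine its rate of growth.

\subsection{Our Techniques}

Consider unit-length jobs. As in~\cite{DKR20}, we cut time into intervals of length $c$. Two comparable jobs in the same interval have to share a machine. Up to constant factors, the task is thus to give each job a \emph{level}, nondecreasing along $\prec$, so that few levels are used and the connected components inside each level have $O(c)$ jobs.

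\paragraph{The algorithm.}
The algorithm of~\cite{DKR20} solves a linear program and groups the jobs into \emph{batches} with nearly the same fractional time. It then applies the random clustering of~\cite{CKR04} to each batch. For the clustering to succeed, a batch may span only $O(1/\log c)$ intervals, and each batch needs $O(\log m)$ rounds. These are the two logarithms in the ratio.

We keep the batches, but let each of them span a small constant fraction of an interval. We use a semidefinite program, which provides a Gaussian variable $g_j$ for each job $j$. Within a batch, comparable jobs have highly correlated variables, and each job is highly correlated with only $O(c)$ others. The rounding is based on
\[
F(j)=\max\{g_i : i\preceq j,\ i\text{ in the batch}\}.
\]
This function has three useful properties.
\begin{enumerate}
\item[(i)] It is nondecreasing along $\prec$.
\item[(ii)] It is a maximum of $O(c)$ Gaussians, so typically $|F(j)|=O(\sqrt{\log c})$.
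\item[(iii)] The difference $F(j)-g_j$ may have a large mean, but its variance is small. Hence two weakly correlated jobs get different values of $\lfloor F\rfloor$ with constant probability.
\end{enumerate}
We define the level of a job as the \emph{sum} of $M$ independent copies of $\lfloor F\rfloor$. This uses $O(M\sqrt{\log c})$ levels, and by (i), comparable jobs on the same level agree in every copy. An averaging argument shows that $M=O(\log m)$ is enough. To show that $M=O(\log c)$ is also enough, we make the covariance matrix sparse and apply the Lov\'asz Local Lemma.

Several of these ingredients have precedents. Semidefinite spreading constraints appear in balanced partitioning~\cite{KNS09}. Maxima of Gaussian projections over neighborhoods, and their concentration, drive the analysis of the Arora--Rao--Vazirani algorithm~\cite{ARV09,Rot16} and the rounding for vertex expansion in~\cite{LRV13}. Our $\lfloor F\rfloor$ plays the role of the random zero sets of~\cite{ALN08,CNR24}, with transitivity of $\prec$ in place of the triangle inequality. Adding up monotone coordinates is the wavefront idea from loop tiling~\cite{IT88}, and the use of the Local Lemma in scheduling goes back to~\cite{LMR94}.

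\paragraph{The hardness result.}
We reduce from Label Cover. The basic gadget has one coordinate for each label, with values in a large set $[q]$. Its precedence constraints are \emph{moves}, each of which may change one coordinate. The delay $c$ is chosen so that a machine can hold a slice of the gadget in which one coordinate is fixed, but not a constant fraction of the gadget. In effect, the schedule must choose a label, and it pays a delay for each move on that label.

Each job also carries counters that record how many moves were made on each label, up to a cap $h$. We chain $h$ gadgets together and pass the counters along the Label Cover projections. A satisfying labeling then pays for at most $h$ moves on any path, and for at most $h$ transitions between gadgets. If there is no good labeling, we want a path that pays for $h$ moves in \emph{each} gadget.

The difficulty is that the schedule may choose a label whose counter is already full, at no cost. We defeat this by merging two histories that have no full counter in common. Then either the merge costs a delay, or the chosen label can still be moved in one of the two histories. The soundness of Label Cover supplies enough disjoint histories to repeat this step $h$ times per gadget.

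The chain of gadgets is a variant of the multilayered construction of~\cite{DGKR05}, and the form of soundness that we use is that of Feige~\cite{Fei98}. The gadget is in the spirit of the long code~\cite{BGS98} and of its uses in scheduling~\cite{BK09,Sve13}.

\subsection{History of the Problem}

\paragraph{Approximation algorithms.}
List scheduling has ratio $c+2$. For unit jobs and unlimited machines, the ratio $4/3$ is known for $c=1$~\cite{MK97}, and $\frac23(c+1)$ for $c\ge2$~\cite{GKMP08}. Polylogarithmic ratios were found independently by Davies et al.~\cite{DKR20} and by Maiti, Rajaraman, Stalfa, Svitkina and Vijayaraghavan~\cite{MRS20}. Later work treated more general models, with larger polylogarithmic ratios. These include related machines with other objectives~\cite{DKR21} and delays that depend additively on jobs and machines~\cite{RSY23}.

\paragraph{Hardness.}
For unit jobs and $c=1$, it is NP-hard to beat $7/6$ with unlimited machines and $5/4$ with $m$ machines~\cite{HLV94}. The extensions to larger $c$ in~\cite{BGK96,GKMP08} give factors $1+\Theta(1/c)$. Even for $c=0$, the factor $2-\varepsilon$ is hard on $m$ machines under a variant of the Unique Games Conjecture~\cite{Sve10}. Superconstant hardness is known when the delays are \emph{non-uniform}. It was shown by Davies et al.~\cite{DKR22}, and recently for unit jobs by Guruswami, Ren and Tang~\cite{GRT26}. Those reductions depend on the freedom to choose different delays for different pairs.

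\paragraph{Duplication model.}
If a job may be run on several machines, then there is a $2$-approximation for unlimited machines~\cite{PY90}. Theorem~\ref{thm:hard} shows that this has no analogue without duplication. For $m$ machines with duplication, the ratio $O(\log c/\log\log c)$ is known when the optimum is at least $c$~\cite{LR02,MRS20}. Maiti et al.~\cite{MRS20} also prove an integrality gap of $\Omega(\sqrt{\log c})$ for their linear program, and they show how to remove duplication at a cost of $O(\log^2n\log m)$.

\section{Preliminaries}

We write $p(U)=\sum_{j\in U}p_j$ and denote the optimal makespan by $\OPT$. The order $\prec$ is transitive. Passing to the transitive closure of a digraph does not change the set of feasible schedules.

\subsection{Gaussian Processes and the Local Lemma}

A maximum of linear functions with gradients of norm at most $\sigma$ is $\sigma$-Lipschitz. The Gaussian Poincar\'e inequality therefore gives the following standard fact.

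\begin{lemma}[{\cite[Theorem 5.8]{BLM13}}]\label{lem:var}
Let $X_1,\dots,X_r$ be centered and jointly Gaussian, each with variance at most $\sigma^2$. Then $\Var(\max_i X_i)\le\sigma^2$.
\end{lemma}

Our Gaussians will not be independent, so we need the algorithmic Local Lemma of Harvey and Vondr\'ak. The statement below is Theorem~1.2 in the arXiv version of~\cite{HV20}, with all $x_i=1/(\Delta+1)$.

\begin{theorem}[Local Lemma with resampling oracles]\label{thm:LLL}
Let $E_1,\dots,E_r$ be events under a distribution $\mu$, and let $G$ be a graph on $[r]$ with degrees at most $\Delta$, where $\Delta\ge1$. Suppose that $\mu(E_i)\le\frac1{e(\Delta+1)}$ for all $i$. Suppose also that in polynomial time we can sample from $\mu$, test each event, and evaluate randomized maps $R_1,\dots,R_r$ with these properties:
\begin{enumerate}
\item[(R1)] If $\omega$ has distribution $\mu$ conditioned on $E_i$, then $R_i(\omega)$ has distribution $\mu$.
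\item[(R2)] If $i'\ne i$ is not adjacent to $i$ and $\omega\notin E_{i'}$, then $R_i(\omega)\notin E_{i'}$.
\end{enumerate}
Then an outcome that avoids all the events can be found with $O(r^2)$ expected calls to the maps, and hence in expected polynomial time.
\end{theorem}

\subsection{List Scheduling}

Given a partition of $J$ into \emph{blocks}, the \emph{block digraph} has an arc $Q\to Q'$ between distinct blocks whenever $j\prec k$ for some $j\in Q$ and $k\in Q'$. The next lemma is Graham's bound~\cite{Gra66} in essentially the form used in~\cite{DKR20}. Its proof is recalled in the Appendix.

\begin{lemma}\label{lem:graham}
If the block digraph is acyclic, then one can find in polynomial time a feasible schedule on $m$ machines with makespan at most
\[
\frac{p(J)}m+\max_{\Pi}\sum_{Q\in\Pi}\big(p(Q)+c\big),
\]
where $\Pi$ ranges over the directed paths of the block digraph.
\end{lemma}

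\subsection{Label Cover}

A \emph{Label Cover} instance consists of a bipartite graph $(Y,Z,E)$, an alphabet $\Sigma$ with $|\Sigma|\ge2$, and a map $\pi_e:\Sigma\to\Sigma$ for each edge $e$. A labeling $\sigma:Y\cup Z\to\Sigma$ \emph{satisfies} the edge $e=(y,z)$ if $\pi_e(\sigma(y))=\sigma(z)$. The \emph{value} of the instance is the largest fraction of edges that one labeling satisfies. The PCP theorem~\cite{AS98,ALMSS98} and parallel repetition~\cite{Raz98} give the following.

\begin{theorem}\label{thm:LC}
There is a constant $\kappa$ such that, given $0<\varepsilon\le\frac12$ and a 3SAT formula of size $N$, one can construct in time $N^{O(\log(1/\varepsilon))}$ a Label Cover instance with $|\Sigma|\le\varepsilon^{-\kappa}$. Its value is $1$ if the formula is satisfiable, and at most $\varepsilon$ otherwise.
\end{theorem}

We use soundness only through a standard consequence for lists.

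\begin{lemma}\label{lem:lists}
Let $r,t\ge1$, and suppose the value is at most $\varepsilon\le1/(rt)^2$. Give each $y\in Y$ a list $L(y)\subseteq\Sigma$ with at most $t$ elements. Then there are $z\in Z$ and edges $e_s=(y^s,z)$ for $s=1,\dots,r$, not necessarily distinct, such that the sets $\pi_{e_s}(L(y^s))$ are pairwise disjoint.
\end{lemma}
\begin{proof}
Choose $z$ with probability proportional to its degree, and then choose $e_1,\dots,e_r$ independently and uniformly among the edges at $z$. Let $\theta$ be the probability that two given sets $\pi_{e_s}(L(y^s))$ intersect.

Define a random labeling as follows. Each $y$ gets a uniform element of $L(y)$. Each $z$ independently picks a uniform edge $e'=(y',z)$ and a uniform $a'\in L(y')$, and gets the label $\pi_{e'}(a')$. Labels that are left undefined, for instance because a list is empty, are arbitrary. A uniformly random edge is satisfied with probability at least $\theta/t^2$, so $\theta\le\varepsilon t^2$. As $\binom r2\theta<1$, some choice makes all the sets disjoint.
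\end{proof}

\section{An Approximation for $\p \mid \Prec, c \mid \Cmax$}

In this section we prove Theorem~\ref{thm:main}. We assume $c\ge2$ and $2\le m\le n$, and we fix
\[
\delta:=10^{-4},\qquad D:=\min\{4c,n\},\qquad \alpha:=\sqrt{\log D}\cdot\log\min\{c,m\}.
\]
As is customary, we treat solutions of semidefinite programs and samples of Gaussians as exact.

\subsection{The Semidefinite Program}

Let $\ell_j:=\lfloor p_j/c\rfloor$. We call $j$ \emph{short} if $\ell_j=0$ and \emph{long} otherwise. The program has a symmetric matrix $A$ indexed by the short jobs, a number $t_j\ge0$ for every job, and a number $S$. One should read $t_j$ as the index of the length-$c$ interval in which $j$ starts. The entry $A_{jk}$ indicates that $j$ and $k$ start in the same interval on the same machine. We minimize $S$ subject to
\begin{align}
&A\text{ is positive semidefinite},\quad A_{jj}=1,\quad A_{jk}\ge0 &&\text{for all short }j,k, \label{eq:psd}\\
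&\textstyle\sum_{k\text{ short}}p_kA_{jk}\le2c &&\text{for all short }j, \label{eq:spread}\\
&t_k\ge t_j+1-A_{jk} &&\text{for all short }j\prec k, \label{eq:delay}\\
&t_k\ge t_j+\ell_j &&\text{for all }j\prec k, \label{eq:long}\\
&S\ge t_j+\ell_j &&\text{for all }j. \label{eq:end}
\end{align}
By \eqref{eq:psd}, all entries of $A$ lie in $[0,1]$. Constraints \eqref{eq:spread} and \eqref{eq:delay} are the analogues of the two main properties of the linear program in~\cite{DKR20}. The rest of the section is devoted to the following rounding theorem.

\begin{theorem}\label{thm:round}
Given a feasible solution $(A,t,S)$, one can find in expected polynomial time a feasible schedule on $m$ machines with makespan $O(\alpha)\cdot\big(c(S+1)+p(J)/m\big)$.
\end{theorem}

We first check that the program is a relaxation.

\begin{lemma}\label{lem:relax}
There is a feasible solution with $S=\OPT/c$.
\end{lemma}
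\begin{proof}
Let $s_j$ be the start times of an optimal schedule, and set $t_j:=\lfloor s_j/c\rfloor$. Set $A_{jk}:=1$ if $t_j=t_k$ and the two jobs share a machine, and $A_{jk}:=0$ otherwise. This is the matrix of an equivalence relation, so \eqref{eq:psd} holds. Short jobs that start in $[tc,(t+1)c)$ end before time $(t+2)c$, which gives \eqref{eq:spread}.

Let $j\prec k$, so that $t_k\ge t_j$. If $A_{jk}=0$, then either $t_k\neq t_j$, or the machines differ and $s_k\ge s_j+c$. In both cases $t_k\ge t_j+1$, which gives \eqref{eq:delay}. Constraints \eqref{eq:long} and \eqref{eq:end} follow from $t_j+\ell_j\le\lfloor(s_j+p_j)/c\rfloor$.
\end{proof}

\subsection{Scheduling a Single Batch of Jobs}

Fix a feasible solution, and let $V$ be a set of short jobs whose values $t_j$ differ by less than $\delta$. A \emph{layering} is a map $\lambda:V\to\setZ$ with $\lambda(i)\le\lambda(j)$ whenever $i\prec j$. Its \emph{blocks} are the connected components of the graph on $V$ that joins comparable jobs with the same value of $\lambda$. The heart of the algorithm is the next lemma.

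\begin{lemma}\label{lem:batch}
One can find in expected polynomial time a layering of $V$ that takes $O(\alpha)$ distinct values and whose blocks $Q$ all satisfy $p(Q)\le8c+2p(V)/m$.
\end{lemma}

For $j\in V$, define
\[
N(j):=\{k\in V: A_{jk}>\tfrac12\},\qquad P(j):=\{i\in V: i\preceq j\}.
\]
A pair $(j,k)$ of jobs in $V$ is \emph{far} if $k\notin N(j)$. This relation is symmetric. The algorithm uses the integer $R:=\lceil2\sqrt{\ln(2000D)}\,\rceil$ and a parameter $M=O(\log\min\{c,m\})$ that we choose later.

\algbox{Layering a Single Batch}{
\begin{enumerate}
\item[(1)] Let $\eta:=\delta/(4c)$. Define a matrix $B$ indexed by $V$ by $B_{jj}:=1+\delta$ and, for $j\ne k$, by $B_{jk}:=A_{jk}^2$ if $A_{jk}\ge\eta$ and $B_{jk}:=0$ otherwise.
\item[(2)] Draw independent centered Gaussian vectors $g^1,\dots,g^M$ with covariance $B$.
\item[(3)] Let $F^r(j):=\max_{i\in P(j)}g^r_i$. Let $f^r(j)$ be the integer in $[-R,R]$ closest to $\lfloor F^r(j)\rfloor$.
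\item[(4)] Return $\lambda(j):=\sum_{r=1}^Mf^r(j)$.
\end{enumerate}}

We begin the analysis with what the constraints say about a batch.

\begin{lemma}\label{lem:near}
For every $j\in V$ we have $p(N(j))\le4c$ and $|N(j)|\le D$. If $i,j\in V$ and $i\prec j$, then $A_{ij}\ge1-\delta$. In particular, $N(j)$ contains $j$ and every job of $V$ comparable to $j$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{eq:spread}, $A\ge0$ and $p_k\ge1$. For the second, \eqref{eq:delay} gives $1-A_{ij}\le t_j-t_i<\delta$.
\end{proof}

The purpose of squaring the entries in step (1) is that the small ones can then be dropped at little cost.

\begin{lemma}\label{lem:cov}
The matrix $B$ is positive definite and has at most $8c^2/\delta$ nonzero entries in each row. If $g$ is a centered Gaussian vector with covariance $B$, then
\[
\Var(g_i-g_j)\le6\delta\quad\text{for } i\in P(j),\qquad \Var(g_j-g_k)\ge\tfrac32\quad\text{for far pairs }(j,k).
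\]
\end{lemma}
\begin{proof}
The matrix $(A_{jk}^2)_{j,k\in V}$ is positive semidefinite by the Schur product theorem. We obtain $B$ from it by adding $\delta I$ and subtracting a symmetric nonnegative matrix, which holds the dropped entries. By \eqref{eq:spread}, the latter has row sums at most $\eta\sum_kA_{jk}\le\delta/2$, so its eigenvalues are at most $\delta/2$. Hence $B$ is positive definite. Again by \eqref{eq:spread}, each row of $A$ has at most $2c/\eta=8c^2/\delta$ entries that are at least $\eta$.

For $i\prec j$, Lemma~\ref{lem:near} gives $\Var(g_i-g_j)=2+2\delta-2A_{ij}^2\le2+2\delta-2(1-\delta)^2\le6\delta$. For a far pair we have $B_{jk}\le\frac14$, so the variance is at least $\frac32$.
\end{proof}

We call $(f^1(j),\dots,f^M(j))$ the \emph{signature} of $j$.

\begin{lemma}\label{lem:mono}
For any vectors $g^1,\dots,g^M$, the map $\lambda$ is a layering with at most $2RM+1$ values, and all jobs in a block have the same signature.
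\end{lemma}
\begin{proof}
If $i\prec j$, then $P(i)\subseteq P(j)$ by transitivity. So $f^r(i)\le f^r(j)$ for every $r$. It follows that $\lambda(i)\le\lambda(j)$, with equality only if the two signatures agree. The values of $\lambda$ are integers in $[-RM,RM]$.
\end{proof}

The key estimate is that far pairs are unlikely to share a signature.

\begin{lemma}\label{lem:sep}
A far pair $(j,k)$ has equal signatures with probability at most $e^{-M/100}$.
\end{lemma}
\begin{proof}
The $M$ coordinates are independent. So we drop the index $r$, and it suffices to show that $\Pr[f(j)=f(k)]\le0.99$. Write $F(j)=g_j+X_j$, where $X_j:=\max_{i\in P(j)}(g_i-g_j)$, and do the same for $k$. By Lemmas~\ref{lem:var} and~\ref{lem:cov}, both $X_j$ and $X_k$ have variance at most $6\delta$. Hence $X:=X_j-X_k$ has variance at most $24\delta$. Let $\beta:=\E[X]$, and consider three events:
\[
\text{(a) }\max\{|F(j)|,|F(k)|\}>R,\qquad \text{(b) }|X-\beta|\ge\tfrac12,\qquad \text{(c) }|g_j-g_k+\beta|\le\tfrac32.
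\]
If none of them occurs, then $|F(j)-F(k)|=|g_j-g_k+X|>1$ and neither value is truncated. In that case $f(j)\ne f(k)$.

Event (a) requires $|g_i|>R$ for one of the at most $2D$ jobs $i\in P(j)\cup P(k)$. Since $\Var(g_i)\le2$, its probability is at most $2D\cdot2e^{-R^2/4}\le0.002$. By Chebyshev's inequality, event (b) has probability at most $96\delta=0.0096$. Finally, $\beta$ is a constant, and the density of $g_j-g_k$ is at most $1/\sqrt{3\pi}$ by Lemma~\ref{lem:cov}. So event (c) has probability at most $3/\sqrt{3\pi}<0.978$. The three bounds sum to less than $0.99$.
\end{proof}

It remains to choose $M$ and to find an outcome in which all blocks are small.

\begin{proof}[Proof of Lemma~\ref{lem:batch}]
In both cases below $M=O(\log\min\{c,m\})$, so Lemma~\ref{lem:mono} bounds the number of values by $O(\alpha)$.

\medskip\noindent\textbf{Case 1: $m\le c$.} Let $M:=\lceil100\ln(2m^2)\rceil$. Let $\Phi$ be the sum of $p_jp_k$ over all ordered far pairs with equal signatures. Lemma~\ref{lem:sep} gives $\E[\Phi]\le p(V)^2/(2m^2)$. We repeat the sampling until $\Phi\le p(V)^2/m^2$. By Markov's inequality this takes at most two attempts in expectation.

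Now let $Q$ be a block with $p(Q)>8c$. By Lemmas~\ref{lem:near} and~\ref{lem:mono},
\[
\Phi\ge\sum_{j\in Q}p_j\cdot p(Q\setminus N(j))\ge p(Q)\big(p(Q)-4c\big)\ge\tfrac12p(Q)^2.
\]
Therefore $p(Q)\le2p(V)/m$.

\medskip\noindent\textbf{Case 2: $m>c$.} Call a far pair $(j,k)$ \emph{critical} if $k$ is comparable to some job in $N(j)$. For a critical pair, let $E_{jk}$ be the event that $j$ and $k$ have equal signatures.

Suppose that none of these events occurs, and let $j$ lie in a block $Q$. If $Q\not\subseteq N(j)$, then some path of comparable jobs in $Q$ starts at $j$ and leaves $N(j)$. Its first job $k$ outside $N(j)$ forms a critical pair with $j$, and $E_{jk}$ occurs by Lemma~\ref{lem:mono}. This is a contradiction. So $Q\subseteq N(j)$ and $p(Q)\le4c$.

We avoid all the events by Theorem~\ref{thm:LLL}. The event $E_{jk}$ depends only on the entries of $g^1,\dots,g^M$ in $U_{jk}:=P(j)\cup P(k)$, and $|U_{jk}|\le8c$. Declare $E_{jk}$ and $E_{j'k'}$ adjacent if $B$ has a nonzero entry in $U_{jk}\times U_{j'k'}$. By Lemma~\ref{lem:near}, each job belongs to at most $2(4c)^2$ critical pairs. A job $i$ can lie in $U_{j'k'}$ only if $j'$ or $k'$ is in $N(i)$, so it lies in at most $4c\cdot 2(4c)^2=128c^3$ of these sets. With Lemma~\ref{lem:cov}, all degrees are at most
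\[
\Delta:=8c\cdot\frac{8c^2}{\delta}\cdot128c^3=O(c^6).
\]
Let $M:=\lceil100\ln(e(\Delta+1))\rceil$. Then $\Pr[E_{jk}]\le\frac1{e(\Delta+1)}$ by Lemma~\ref{lem:sep}.

We still need the resampling maps. Fix a critical pair, write $U:=U_{jk}$, and let $T:=B_{V,U}B_{U,U}^{-1}$. The map replaces each $g^r$ by
\[
(g^r-Tg^r_U)+T\tilde g^r_U,
\]
where the $\tilde g^r_U$ are fresh independent centered Gaussian vectors with covariance $B_{U,U}$. The vector $g^r-Tg^r_U$ is uncorrelated with $g^r_U$, and hence independent of it. So conditioning on $E_{jk}$ does not change the joint distribution of the vectors $g^r-Tg^r_U$, and (R1) follows. Row $i$ of $T$ is zero unless $B_{iu}\ne0$ for some $u\in U$. So the map changes no entry on which a non-adjacent event depends, and (R2) follows. There are at most $n^2$ events, so the expected running time is polynomial.
\end{proof}

\subsection{The Complete Algorithm}

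We now layer the batches one at a time and leave the assignment of machines to list scheduling.

\algbox{The Complete Algorithm}{
\begin{enumerate}
\item[(1)] Solve the semidefinite program. Put job $j$ into batch $b(j):=\lfloor t_j/\delta\rfloor$.
\item[(2)] For each nonempty batch $b$, apply Lemma~\ref{lem:batch} to the set $V_b$ of its short jobs. This gives values $\lambda(j)$ and a partition of $V_b$ into blocks.
\item[(3)] Make each long job $j$ a block by itself, with $\lambda(j):=\infty$.
\item[(4)] Schedule all blocks by Lemma~\ref{lem:graham}.
\end{enumerate}}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
The pair $(b,\lambda)$ is constant on each block. We claim that it increases strictly, in lexicographic order, along every arc of the block digraph. Let $j\prec k$ lie in different blocks. By \eqref{eq:long} we have $b(j)\le b(k)$. If $b(j)=b(k)$, then \eqref{eq:long} also shows that $j$ is short. If $k$ is long, then $\lambda(j)<\infty=\lambda(k)$. If $k$ is short, then $\lambda(j)\le\lambda(k)$, and equality would put $j$ and $k$ in the same block. This proves the claim, so the block digraph is acyclic.

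Fix a directed path $\Pi$. There are at most $S/\delta+1=O(S+1)$ batches, and by the claim $\Pi$ contains $O(\alpha)$ blocks from each. So $c|\Pi|=O(\alpha)\cdot c(S+1)$. The blocks of short jobs on $\Pi$ have total length at most
\[
O(\alpha)\sum_b\Big(8c+\frac{2p(V_b)}m\Big)=O(\alpha)\Big(c(S+1)+\frac{p(J)}m\Big).
\]
Let $j_1,\dots,j_r$ be the long jobs on $\Pi$, in order. For $s<r$, the block after $j_s$ contains a successor of $j_s$. As $1/\delta$ is an integer, \eqref{eq:long} gives $b(j_{s+1})\ge b(j_s)+\ell_{j_s}/\delta$. Hence $t_{j_r}\ge\sum_{s<r}\ell_{j_s}$, and \eqref{eq:end} gives $\sum_{s\le r}\ell_{j_s}\le S$. A long job has $p_j\le2c\ell_j$, so the long jobs on $\Pi$ have total length at most $2cS$. The theorem now follows from Lemma~\ref{lem:graham}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $p(J)/m\le\OPT$, and $cS\le\OPT$ by Lemma~\ref{lem:relax}. If $\OPT>c$, then Theorem~\ref{thm:round} gives makespan $O(\alpha)\cdot\OPT$.

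If $\OPT\le c$, then an optimal schedule never communicates, as noted in~\cite{DKR20}. So each connected component of the comparability graph of $\prec$ has total length at most $\OPT$. Assigning whole components greedily to a least loaded machine then gives makespan at most $p(J)/m+\OPT\le2\,\OPT$. We compute both schedules and return the better one.
\end{proof}

\section{Hardness of $\p\infty \mid \Prec, p_j=1, c \mid \Cmax$}

The main result of this section is the following reduction.

\begin{theorem}\label{thm:red}
There is a constant $C$ such that the following holds for all integers $h\ge2$ and $c\ge\exp(\exp(Ch^3))$. Given a 3SAT formula of size $N$, one can construct in time $N^{O(h^3)}c^{O(1)}$ an instance of $\p\infty \mid \Prec, p_j=1, c \mid \Cmax$ with delay $c$, such that
\begin{enumerate}
\item[(i)] if the formula is satisfiable, then $\OPT\le4hc$;
\item[(ii)] if it is not, then $\OPT>h^2c$.
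\end{enumerate}
\end{theorem}

Let us first see why this is enough.

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
An algorithm with ratio at most $h/4$ distinguishes the two cases. For (a), fix $c$ and take $h:=\lfloor(C^{-1}\ln\ln c)^{1/3}\rfloor$. The reduction then runs in polynomial time. For (b), take $c:=N$ and the same formula for $h$. The running time and the number $n$ of jobs are at most $N^{O(\log\log N)}$. So $\log\log n=O(\log\log N)$, and $h/4=\Omega((\log\log n)^{1/3})$.
\end{proof}

\subsection{The Construction}

Apply Theorem~\ref{thm:LC} with $\varepsilon:=2^{-2h^2}$ to obtain a Label Cover instance $(Y,Z,E,\Sigma,\pi)$. Fix a symbol $0\in\Sigma$. Let $\Lambda:=\Sigma^h$ and $d:=|\Lambda|\le2^{2\kappa h^3}$. From now on, a \emph{label} is an element $a=(a_1,\dots,a_h)$ of $\Lambda$.

Let $q$ be the largest integer with $((h+1)q)^{d-1}\le c$. If $C$ is large enough, then
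\begin{equation}\label{eq:q}
q\ge\big(2dh^2(h+1)^{2d+1}\big)^d,
\end{equation}
because this only requires $\ln c$ to exceed a quantity of order $d^3\log h=2^{O(h^3)}$. The maximality of $q$ gives
\begin{equation}\label{eq:c}
((h+1)q)^{d-1}\le c<(2(h+1)q)^{d-1}.
\end{equation}

\paragraph{Nodes and links.}
For $i=1,\dots,h$, a \emph{node of stage $i$} is a tuple $(z,y_{i+1},\dots,y_h)\in Z\times Y^{h-i}$. For every $i\ge2$, every edge $e=(y,z)$, every $z'\in Z$ and all $y_{i+1},\dots,y_h\in Y$, there is a \emph{link} from the node $u$ of stage $i-1$ to the node $v$ of stage $i$, where
\[
u=(z',y,y_{i+1},\dots,y_h),\qquad v=(z,y_{i+1},\dots,y_h).
\]
This link carries the map $\varphi:\Lambda\to\Lambda$ given by
\[
\varphi(a):=(0,\dots,0,\pi_e(a_i),a_{i+1},\dots,a_h).
\]

\paragraph{States and positions.}
A \emph{state} is a vector of counters $x\in\{0,\dots,h\}^\Lambda$, and a \emph{position} is a vector $\omega\in[q]^\Lambda$. We write $\supp(x)$ for the set of labels $a$ with $x(a)>0$, and $\mathbf 1_a$ for the unit vector of the label $a$. The coordinatewise maximum of two states is $x\vee x'$. For the map $\varphi$ of a link, we define the state $\varphi_*x$ by
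\[
(\varphi_*x)(b):=\max\{x(a):\varphi(a)=b\},
\]
where the maximum of the empty set is $0$. Thus $\supp(\varphi_*x)=\varphi(\supp(x))$.

\paragraph{Jobs.}
There is a unit-length job $(v,x,\omega)$ for every node $v$, state $x$ and position $\omega$. The order $\prec$ is the transitive closure of two kinds of arcs.
\begin{itemize}
\item \textbf{Moves on a label $a$.} If $x(a)<h$ and $\omega'$ agrees with $\omega$ on all labels other than $a$, there is an arc $(v,x,\omega)\to(v,x+\mathbf 1_a,\omega')$. This includes the case $\omega'=\omega$.
\item \textbf{Transfers.} For every link from $u$ to $v$ with map $\varphi$, every state $x$ and \emph{all} positions $\omega,\omega'$, there is an arc $(u,x,\omega)\to(v,\varphi_*x,\omega')$.
\end{itemize}
Transfers increase the stage, and moves increase the sum of the counters, so the digraph is acyclic. Each node has $((h+1)q)^d\le c^2$ jobs, and there are at most $h(|Y|+|Z|)^h=N^{O(h^3)}$ nodes. The construction therefore takes the time claimed in Theorem~\ref{thm:red}.

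\subsection{Completeness}

\begin{lemma}\label{lem:yes}
If some labeling $\sigma$ satisfies all edges, then $\OPT\le4hc$.
\end{lemma}
\begin{proof}
For a node $v=(z,y_{i+1},\dots,y_h)$ of stage $i$, define the label
\[
a^v:=(0,\dots,0,\sigma(z),\sigma(y_{i+1}),\dots,\sigma(y_h)).
\]
Every link from $u$ to $v$ satisfies $\varphi(a^u)=a^v$. Give the job $(v,x,\omega)$ the level $i+x(a^v)\in\{1,\dots,2h\}$. Put two jobs in the same \emph{group} if they have the same node $v$, the same $x(a^v)$ and the same $\omega(a^v)$. By \eqref{eq:c}, a group has at most $c$ jobs.

A move on a label other than $a^v$ stays in its group. A move on $a^v$ raises the level. A transfer raises the level as well, since the stage increases and $(\varphi_*x)(a^v)\ge x(a^u)$. Hence comparable jobs either lie in the same group or have strictly increasing levels.

Give every group its own machine. Run a group of level $\rho$ in topological order during $[(2\rho-2)c,(2\rho-1)c)$. Different levels are at least $c$ time units apart, so this schedule is feasible. It ends before time $4hc$.
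\end{proof}

\subsection{Soundness}

Suppose that the Label Cover instance has value at most $\varepsilon$. For the sake of contradiction, fix a schedule with makespan at most $h^2c$. If a job $j$ starts at time $s_j$, define its \emph{level} as $\lambda(j):=\lfloor s_j/c\rfloor\in\{0,\dots,h^2-1\}$. We use only three properties of the schedule.
\begin{enumerate}
\item[(S1)] Levels are nondecreasing along $\prec$.
\item[(S2)] Comparable jobs of the same level run on the same machine.
\item[(S3)] A machine runs at most $c$ jobs of any one level.
\end{enumerate}
Our goal is to find a job of level at least $h^2$. We start with an elementary fact about dense sets of positions. Two positions are \emph{adjacent} if they differ in exactly one coordinate.

\begin{lemma}\label{lem:dense}
A set $W$ of $\theta q^d>0$ positions has a connected subset of size at least $(\theta q/d)^d$.
\end{lemma}
\begin{proof}
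A \emph{line} is a set of $q$ positions that agree outside one coordinate. There are $dq^{d-1}$ lines. As long as some line contains at least one but fewer than $\theta q/d$ of the remaining points of $W$, delete those points. Each line is used at most once, so fewer than $\theta q^d$ points are deleted, and a nonempty set $W'$ remains.

Start at any point of $W'$, and choose values for the $d$ coordinates one after the other, staying in $W'$. Each step offers at least $\theta q/d$ values, including the current one. Different sequences of choices end at different points.
\end{proof}

Call two states $x,x'$ \emph{compatible} if no label $a$ has $x(a)=x'(a)=h$. Their set of \emph{extensions} is
\[
\mathrm{Ext}(x,x'):=\{x\vee x'\}\cup\{x+\mathbf 1_a:x(a)<h\}\cup\{x'+\mathbf 1_a:x'(a)<h\}.
\]
The next lemma is the only place where the capacity of a machine is used. It says that at a suitable position, two compatible states always have an extension that gains a level.

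\begin{lemma}\label{lem:gain}
Every node $v$ has a position $\omega_v$ such that $\lambda_v(x):=\lambda(v,x,\omega_v)$ satisfies
\begin{equation}\label{eq:gain}
\max_{w\in\mathrm{Ext}(x,x')}\lambda_v(w)\ \ge\ \min\{\lambda_v(x),\lambda_v(x')\}+1
\end{equation}
for all compatible states $x,x'$.
\end{lemma}
\begin{proof}
For compatible $x,x'$ and a level $\rho$, let $W(x,x',\rho)$ be the set of positions $\omega$ such that
\[
\lambda(v,w,\omega)=\rho\qquad\text{for all }w\in\{x,x'\}\cup\mathrm{Ext}(x,x').
\]
Moves that keep the position show that $(v,w,\omega)\preceq(v,w',\omega)$ whenever $w\le w'$ coordinatewise. Now $x\vee x'$ lies above both $x$ and $x'$, and every extension lies above one of them. So by (S1), if \eqref{eq:gain} fails for $x,x'$ at a position $\omega$, then $\omega\in W(x,x',\rho)$ for some $\rho$. It suffices to show that these sets do not cover all positions.

Fix a nonempty $W=W(x,x',\rho)$, and write $|W|=\theta q^d$. For $\omega\in W$, the jobs $(v,w,\omega)$ with $w\in\{x,x'\}\cup\mathrm{Ext}(x,x')$ have the same level and are connected by comparabilities. By (S2) they run on one machine, which we call the machine of $\omega$.

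Let $\omega,\omega'\in W$ differ only at the label $a$. By compatibility, some $w\in\{x,x'\}$ has $w(a)<h$. Then $(v,w,\omega)\to(v,w+\mathbf 1_a,\omega')$ is a move between two jobs of level $\rho$. So $\omega$ and $\omega'$ have the same machine.

It follows that, as $\omega$ ranges over a connected subset of $W$, the jobs $(v,x,\omega)$ all run on one machine at level $\rho$. By (S3), Lemma~\ref{lem:dense} and \eqref{eq:c},
\[
\Big(\frac{\theta q}d\Big)^d\le c<(2(h+1))^dq^{d-1},\qquad\text{and so}\qquad\theta<2d(h+1)\,q^{-1/d}.
\]
There are at most $(h+1)^{2d}h^2$ triples $(x,x',\rho)$. By \eqref{eq:q}, their sets together contain fewer than $q^d$ positions.
\end{proof}

We fix such a position $\omega_v$ for every node. Transfers join all pairs of positions, so by (S1) every link from $u$ to $v$ satisfies
\begin{equation}\label{eq:transfer}
\lambda_v(\varphi_*x)\ge\lambda_u(x)\qquad\text{for all states }x.
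\end{equation}
Next we apply Lemma~\ref{lem:gain} along a binary tree, to gain $h$ levels inside one node.

\begin{lemma}\label{lem:merge}
Let $x^1,\dots,x^{2^h}$ be states with pairwise disjoint supports. Suppose that $\lambda_v(x^s)\ge\rho$ and $|\supp(x^s)|<t$ for all $s$, where $t$ is an integer. Then some state $x$ has $\lambda_v(x)\ge\rho+h$ and $|\supp(x)|<2^ht$.
\end{lemma}
\begin{proof}
For $I\subseteq[2^h]$, let $\Lambda_I:=\bigcup_{s\in I}\supp(x^s)$. We show by induction on $r=0,\dots,h$ that every $I$ of size $2^r$ has a state $x$ with
\[
\lambda_v(x)\ge\rho+r,\qquad |\supp(x)|\le2^rt-1,\qquad x(a)\le r\ \text{ for all }a\notin\Lambda_I.
\]
For $r=0$ the given states work. For $r\ge1$, split $I$ into halves $I',I''$, with states $x',x''$. The sets $\Lambda_{I'}$ and $\Lambda_{I''}$ are disjoint. So every label has a counter of at most $r-1<h$ in one of the two states, and the states are compatible.

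Lemma~\ref{lem:gain} gives $x\in\mathrm{Ext}(x',x'')$ with $\lambda_v(x)\ge\rho+r$. We have $x\le(x'\vee x'')+\mathbf 1_a$ for some label $a$. Hence $x$ is at most $r$ outside $\Lambda_I$, and its support has size at most $2(2^{r-1}t-1)+1=2^rt-1$.
\end{proof}

The soundness of Label Cover provides the disjoint supports at each stage.

\begin{lemma}\label{lem:stages}
For every $i\in\{1,\dots,h\}$ and all $y_{i+1},\dots,y_h\in Y$, there are $z\in Z$ and a state $x$ such that the node $v=(z,y_{i+1},\dots,y_h)$ satisfies $\lambda_v(x)\ge ih$, and $|\supp(x)|<2^{ih}$.
\end{lemma}
\begin{proof}
We use induction on $i$. For $i=1$, take any $z$ and apply Lemma~\ref{lem:merge} to $2^h$ copies of the zero state, with $\rho=0$ and $t=1$.

Let $i\ge2$, fix $y_{i+1},\dots,y_h$, and put $t:=2^{(i-1)h}$. For each $y\in Y$, the induction hypothesis gives a node $u_y=(z_y,y,y_{i+1},\dots,y_h)$ and a state $x_y$ with
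\[
\lambda_{u_y}(x_y)\ge(i-1)h,\qquad|\supp(x_y)|<t.
\]
Define the list $L(y):=\{a_i:a\in\supp(x_y)\}\subseteq\Sigma$. Since $2^ht\le2^{h^2}$, we have $\varepsilon\le1/(2^ht)^2$. So Lemma~\ref{lem:lists} gives a vertex $z$ and edges $e_s=(y^s,z)$ for $s=1,\dots,2^h$, such that the sets $\pi_{e_s}(L(y^s))$ are pairwise disjoint.

Let $v:=(z,y_{i+1},\dots,y_h)$. The edge $e_s$ defines a link from $u_{y^s}$ to $v$. Let $\varphi$ be its map, and set $x^s:=\varphi_*x_{y^s}$. Then $|\supp(x^s)|<t$, and $\lambda_v(x^s)\ge(i-1)h$ by \eqref{eq:transfer}. Every label in $\supp(x^s)$ has its $i$-th coordinate in $\pi_{e_s}(L(y^s))$, so these supports are pairwise disjoint. Lemma~\ref{lem:merge} now gives the required state.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Part (i) is Lemma~\ref{lem:yes}. For part (ii), a schedule with makespan at most $h^2c$ has all its levels below $h^2$. But Lemma~\ref{lem:stages} with $i=h$ produces a job of level at least $h^2$.
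\end{proof}

\section*{Discussion and Open Problems}

For $\p\infty \mid \Prec, c \mid \Cmax$, the best ratio achievable in polynomial time lies between $\Omega((\log\log c)^{1/3})$ and $O(\log^{3/2}c)$, and this gap is wide. On the algorithmic side, we do not know whether $O(\log c)$ is possible. Our rounding uses the full strength of constraint \eqref{eq:spread} only to make the covariance matrix sparse, so there may be room for improvement. On the hardness side, the natural goal is $(\log c)^{\Omega(1)}$. Our reduction loses one exponential by giving each label its own coordinate, and a second one in the number of labels. Finally, both of our results leave open whether a ratio that is polylogarithmic in $m$ and independent of $c$ can be achieved.

\begin{thebibliography}{DKR{$^+$}22}

\bibitem[ALM{$^+$}98]{ALMSS98}
S.~Arora, C.~Lund, R.~Motwani, M.~Sudan, and M.~Szegedy.
\newblock Proof verification and the hardness of approximation problems.
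\newblock {\em J. ACM}, 45(3):501--555, 1998.

\bibitem[ALN08]{ALN08}
S.~Arora, J.~R. Lee, and A.~Naor.
\newblock Euclidean distortion and the sparsest cut.
\newblock {\em J. Amer. Math. Soc.}, 21(1):1--21, 2008.

\bibitem[ARV09]{ARV09}
S.~Arora, S.~Rao, and U.~Vazirani.
\newblock Expander flows, geometric embeddings and graph partitioning.
\newblock {\em J. ACM}, 56(2), 2009.

\bibitem[AS98]{AS98}
S.~Arora and S.~Safra.
\newblock Probabilistic checking of proofs: a new characterization of NP.
\newblock {\em J. ACM}, 45(1):70--122, 1998.

\bibitem[Ban17]{Ban17}
N.~Bansal.
\newblock Scheduling open problems: old and new.
\newblock Talk at MAPSP, 2017.

\bibitem[BGK96]{BGK96}
E.~Bampis, A.~Giannakos, and J.-C. K\"onig.
\newblock On the complexity of scheduling with large communication delays.
\newblock {\em European J. Oper. Res.}, 94(2):252--260, 1996.

\bibitem[BGS98]{BGS98}
M.~Bellare, O.~Goldreich, and M.~Sudan.
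\newblock Free bits, PCPs, and nonapproximability---towards tight results.
\newblock {\em SIAM J. Comput.}, 27(3):804--915, 1998.

\bibitem[BK09]{BK09}
N.~Bansal and S.~Khot.
\newblock Optimal long code test with one free bit.
\newblock In {\em FOCS}, 2009.

\bibitem[BLM13]{BLM13}
S.~Boucheron, G.~Lugosi, and P.~Massart.
\newblock {\em Concentration Inequalities: A Nonasymptotic Theory of Independence}.
\newblock Oxford University Press, 2013.

\bibitem[CKR04]{CKR04}
G.~C\u{a}linescu, H.~Karloff, and Y.~Rabani.
\newblock Approximation algorithms for the 0-extension problem.
\newblock {\em SIAM J. Comput.}, 34(2):358--372, 2004.

\bibitem[CNR24]{CNR24}
A.~Chang, A.~Naor, and K.~Ren.
\newblock Random zero sets with local growth guarantees.
\newblock Preprint, 2024.

\bibitem[DGKR05]{DGKR05}
I.~Dinur, V.~Guruswami, S.~Khot, and O.~Regev.
\newblock A new multilayered PCP and the hardness of hypergraph vertex cover.
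\newblock {\em SIAM J. Comput.}, 34(5):1129--1146, 2005.

\bibitem[DKR{$^+$}20]{DKR20}
S.~Davies, J.~Kulkarni, T.~Rothvoss, J.~Tarnawski, and Y.~Zhang.
\newblock Scheduling with communication delays via LP hierarchies and clustering.
\newblock In {\em FOCS}, 2020. arXiv:2004.09682.

\bibitem[DKR{$^+$}21]{DKR21}
S.~Davies, J.~Kulkarni, T.~Rothvoss, J.~Tarnawski, and Y.~Zhang.
\newblock Scheduling with communication delays via LP hierarchies and clustering II: weighted completion times on related machines.
\newblock In {\em SODA}, 2021.

\bibitem[DKR{$^+$}22]{DKR22}
S.~Davies, J.~Kulkarni, T.~Rothvoss, S.~Sandeep, J.~Tarnawski, and Y.~Zhang.
\newblock On the hardness of scheduling with non-uniform communication delays.
\newblock In {\em SODA}, 2022. arXiv:2105.00111.

\bibitem[Fei98]{Fei98}
U.~Feige.
\newblock A threshold of $\ln n$ for approximating set cover.
\newblock {\em J. ACM}, 45(4):634--652, 1998.

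\bibitem[GKMP08]{GKMP08}
R.~Giroudeau, J.-C. K\"onig, F.~K. Moulai, and J.~Palaysi.
\newblock Complexity and approximation for precedence constrained scheduling problems with large communication delays.
\newblock {\em Theoret. Comput. Sci.}, 401(1):107--119, 2008.

\bibitem[Gra66]{Gra66}
R.~L. Graham.
\newblock Bounds for certain multiprocessing anomalies.
\newblock {\em Bell System Tech. J.}, 45(9):1563--1581, 1966.

\bibitem[GRT26]{GRT26}
V.~Guruswami, X.~Ren, and S.~Tang.
\newblock Inapproximability of unique-machine precedence scheduling for unit-length jobs.
\newblock arXiv:2607.26590, 2026.

\bibitem[HLV94]{HLV94}
J.~A. Hoogeveen, J.~K. Lenstra, and B.~Veltman.
\newblock Three, four, five, six, or the complexity of scheduling with communication delays.
\newblock {\em Oper. Res. Lett.}, 16(3):129--137, 1994.

\bibitem[HV20]{HV20}
N.~J.~A. Harvey and J.~Vondr\'ak.
\newblock An algorithmic proof of the Lov\'asz Local Lemma via resampling oracles.
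\newblock {\em SIAM J. Comput.}, 49(2):394--428, 2020. arXiv:1504.02044.

\bibitem[IT88]{IT88}
F.~Irigoin and R.~Triolet.
\newblock Supernode partitioning.
\newblock In {\em POPL}, 1988.

\bibitem[KNS09]{KNS09}
R.~Krauthgamer, J.~Naor, and R.~Schwartz.
\newblock Partitioning graphs into balanced components.
\newblock In {\em SODA}, 2009.

\bibitem[LMR94]{LMR94}
F.~T. Leighton, B.~M. Maggs, and S.~B. Rao.
\newblock Packet routing and job-shop scheduling in $O(\text{congestion}+\text{dilation})$ steps.
\newblock {\em Combinatorica}, 14(2):167--186, 1994.

\bibitem[LR02]{LR02}
R.~Lepere and C.~Rapine.
\newblock An asymptotic $O(\ln\rho/\ln\ln\rho)$-approximation algorithm for the scheduling problem with duplication on large communication delay graphs.
\newblock In {\em STACS}, 2002.

\bibitem[LRV13]{LRV13}
A.~Louis, P.~Raghavendra, and S.~Vempala.
\newblock The complexity of approximating vertex expansion.
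\newblock In {\em FOCS}, 2013.

\bibitem[MK97]{MK97}
A.~Munier and J.-C. K\"onig.
\newblock A heuristic for a scheduling problem with communication delays.
\newblock {\em Oper. Res.}, 45(1):145--147, 1997.

\bibitem[MRS{$^+$}20]{MRS20}
B.~Maiti, R.~Rajaraman, D.~Stalfa, Z.~Svitkina, and A.~Vijayaraghavan.
\newblock Scheduling precedence-constrained jobs on related machines with communication delay.
\newblock In {\em FOCS}, 2020. arXiv:2004.10776.

\bibitem[PY90]{PY90}
C.~H. Papadimitriou and M.~Yannakakis.
\newblock Towards an architecture-independent analysis of parallel algorithms.
\newblock {\em SIAM J. Comput.}, 19(2):322--328, 1990.

\bibitem[Raz98]{Raz98}
R.~Raz.
\newblock A parallel repetition theorem.
\newblock {\em SIAM J. Comput.}, 27(3):763--803, 1998.

\bibitem[Rot16]{Rot16}
T.~Rothvoss.
\newblock Lecture notes on the ARV algorithm for sparsest cut.
\newblock arXiv:1607.00854, 2016.

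\bibitem[RS87]{RS87}
V.~J. Rayward-Smith.
\newblock UET scheduling with unit interprocessor communication delays.
\newblock {\em Discrete Appl. Math.}, 18(1):55--71, 1987.

\bibitem[RSY23]{RSY23}
R.~Rajaraman, D.~Stalfa, and S.~Yang.
\newblock Scheduling under non-uniform job and machine delays.
\newblock In {\em ICALP}, 2023. arXiv:2207.13121.

\bibitem[Sve10]{Sve10}
O.~Svensson.
\newblock Conditional hardness of precedence constrained scheduling on identical machines.
\newblock In {\em STOC}, 2010.

\bibitem[Sve13]{Sve13}
O.~Svensson.
\newblock Hardness of vertex deletion and project scheduling.
\newblock {\em Theory Comput.}, 9:759--781, 2013.

\bibitem[SW99]{SW99}
P.~Schuurman and G.~J. Woeginger.
\newblock Polynomial time approximation algorithms for machine scheduling: ten open problems.
\newblock {\em J. Scheduling}, 2(5):203--213, 1999.

\end{thebibliography}

\appendix
\section*{Appendix: The analysis of list scheduling}

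\begin{proof}[Proof of Lemma~\ref{lem:graham}]
Call a block \emph{ready} at time $\tau$ if all its in-neighbors in the block digraph have ended by time $\tau-c$. A block without in-neighbors is ready at time $0$. Whenever a machine is idle and some block is ready but not yet started, start that block on that machine, and run its jobs consecutively in topological order. This schedule is feasible. Decisions are made only at time $0$, when a block ends, and $c$ time units after a block ends, so it can be computed in polynomial time.

Let $Q_1$ be a block that ends last. While $Q_s$ has in-neighbors, let $Q_{s+1}$ be one of them that ends last. These blocks form a directed path $\Pi$. At every moment before the makespan, one of three things is true: a block of $\Pi$ is running, a block of $\Pi$ ended at most $c$ time units ago, or a block of $\Pi$ is ready but not yet started. The first two cases account for at most $\sum_{Q\in\Pi}(p(Q)+c)$ time units. In the third case all $m$ machines are busy, which accounts for at most $p(J)/m$ time units.
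\end{proof}

\end{document}
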